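\documentclass[12pt]{extarticle}
\usepackage{amsmath, amsthm, amssymb, hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\per}{\operatorname{per}}

\title{\textbf{The KP equation defines the Jacobian locus as a scheme}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
By Shiota's theorem, the Kadomtsev-Petviashvili equation singles out the set of Jacobians among indecomposable principally polarized abelian varieties. We show that it also yields the ideal of that set. The universal scheme of theta function solutions is smooth, and it is isomorphic to a jet bundle over the universal curve. Eliminating the parameters produces an explicit matrix of theta constants in every genus. The annihilator of its cokernel is the ideal of the Jacobian locus, and its minors generate this ideal away from the hyperelliptic locus. It follows that the least residual in the KP equation is comparable to the distance from the Jacobian locus.
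\end{abstract}

\section{Introduction}\label{sec1}

Let $g\geq 3$ and let $\HH_g$ be the space of complex symmetric $g\times g$ matrices $B$ with negative definite real part. Each $B$ determines the abelian variety $A=\CC^g/(2\pi i\ZZ^g+B\ZZ^g)$ and the series
$$
\theta({\bf z})=\sum_{{\bf n}\in\ZZ^g}\exp\bigl(\tfrac12{\bf n}^TB{\bf n}+{\bf n}^T{\bf z}\bigr),
\qquad
\hat\theta[\varepsilon]({\bf z})=\sum_{{\bf n}\in\ZZ^g+\varepsilon/2}\exp\bigl({\bf n}^TB{\bf n}+{\bf n}^T{\bf z}\bigr),
$$
where $\varepsilon\in\{0,1\}^g$. As in \cite{ACS}, a {\em theta constant} is the value at ${\bf z}=0$ of some $\hat\theta[\varepsilon]$ or of one of its derivatives. We write $\HH_g^\circ$ for the open set of indecomposable $B$, that is, those for which the divisor $\Theta=\{\theta=0\}$ is irreducible. The {\em Jacobian locus} $\mathcal J_g\subset\HH_g^\circ$ consists of the Riemann matrices of smooth curves. The Schottky problem asks for its equations.

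Given $U,V,W\in\CC^g$, we let the subscripts $x,y,t$ denote the directional derivatives $\partial_U,\partial_V,\partial_W$. The Kadomtsev-Petviashvili (KP) equation for $\theta$, with constants $c,d\in\CC$, is
\begin{equation}\label{eq:hirota}
\theta\theta_{xxxx}-4\theta_x\theta_{xxx}+3\theta_{xx}^2+4(\theta_x\theta_t-\theta\theta_{xt})
+6c(\theta\theta_{xx}-\theta_x^2)+3(\theta\theta_{yy}-\theta_y^2)+8d\,\theta^2=0.
\end{equation}
By the addition formula, the left side equals $8\sum_\varepsilon\hat\theta[\varepsilon](2{\bf z})F[\varepsilon]$, where
\begin{equation}\label{eq:quartics}
F[\varepsilon]\,=\,\bigl(\partial_U^4-\partial_U\partial_W+\tfrac32c\,\partial_U^2+\tfrac34\partial_V^2+d\bigr)\hat\theta[\varepsilon](0)
\end{equation}
are the $2^g$ {\em Dubrovin quartics} \cite{ACS,Dub}. So \eqref{eq:hirota} holds for all ${\bf z}$ exactly when the $F[\varepsilon]$ vanish. Krichever constructed such solutions from curves, and Shiota \cite{Shi} proved Novikov's conjecture that a solution with $U\neq0$ exists only for Jacobians.

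Agostini, \c{C}elik and Sturmfels \cite{ACS} studied the threefold of solutions for a fixed curve. In \cite[\S5]{ACS} they posed the problem of eliminating $U,V,W$ from \eqref{eq:quartics}, so as to obtain defining equations for $\mathcal J_g$ and to recover Schottky's modular form when $g=4$. Shiota's theorem determines only the radical of the ideal that such an elimination returns. In this article we determine the ideal itself.

The {\em universal Dubrovin scheme} is the complex space, a priori not reduced,
$$
\mathcal D_g\,=\,\bigl\{(B,U,V,W,c,d)\in\HH_g^\circ\times\CC^{3g+2}\;:\;U\neq0,\ F[\varepsilon]=0\text{ for all }\varepsilon\bigr\}.
$$
Let $\mathcal P_g$ be the moduli space of smooth curves of genus $g$ with a symplectic homology basis, a point, and the $3$-jet of a local coordinate at that point. It is a manifold of dimension $3g+1$.

\begin{theorem}\label{thm:main}
Krichever's construction is an isomorphism of complex spaces $\Phi:\mathcal P_g\to\mathcal D_g$. In particular, the Dubrovin quartics generate the ideal of a complex manifold.
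\end{theorem}

This is Novikov's conjecture over an arbitrary base, nilpotents included: every family of solutions comes from a unique family of curves. It allows us to carry out the elimination by linear algebra. In Definition \ref{def:matrix} we write down a matrix $M(B)$ with $m=\binom{10g-10}{g-2}$ rows. Its entries are polynomials with rational coefficients in the theta constants occurring in \eqref{eq:quartics}.

\begin{theorem}\label{thm:matrix}
The following statements hold on $\HH_g^\circ$.
\begin{enumerate}
\item The corank $m-\operatorname{rank}M(B)$ is $0$ for $B\notin\mathcal J_g$. It is $2g-2$ for non-hyperelliptic Jacobians, and it is $(g-1)^2$ for hyperelliptic Jacobians.
\item The annihilator of the cokernel of $M$ is the ideal sheaf $\mathcal I(\mathcal J_g)$ of all holomorphic functions that vanish on $\mathcal J_g$.
\item Away from the hyperelliptic locus, the minors of size $m-2g+3$ generate $\mathcal I(\mathcal J_g)$.
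\item For $g\geq4$, the minors of size $m-(g-1)^2+1$ generate the ideal sheaf of the hyperelliptic locus.
\end{enumerate}
\end{theorem}

\begin{example}[$g=4,5$]
In genus four, $M(B)$ has $435$ rows, and its rank is $435$, $429$ or $426$. Here $\mathcal I(\mathcal J_4)$ is generated by the Schottky form of weight $8$, by Igusa's theorem \cite{Igu}. Hence that form generates the annihilator in part 2. It divides all $430\times430$ minors, and the quotients have no common zero in $\HH_4^\circ$ outside the hyperelliptic locus. Thus elimination returns the Schottky form, as hoped for in \cite{ACS}, and it does so with multiplicity one. In genus five there are $9880$ rows. The minors of size $9873$ cut out $\mathcal J_5$, and they generate its ideal at every non-hyperelliptic point.
\end{example}

We are not aware of earlier equations that were shown to define $\mathcal J_g$ as a scheme for $g\geq5$. The Schottky-Jung relations \cite{vG} and the explicit equations of Farkas, Grushevsky and Salvati Manni \cite{FGS} exhibit the Jacobian locus as an irreducible component. Green's theorem on quadrics of rank four \cite{Gre} is an infinitesimal statement of the same kind as ours, but it concerns the Andreotti-Mayer locus, which has other components. The characterizations in \cite{ACP,AD1,AD2,Kri,Shi,Wel} treat one abelian variety at a time, as does the recent proof of the $\Gamma_{00}$ conjecture \cite{GS}. Grushevsky \cite[\S7]{Gru} eliminated the parameters from the KP equation set-theoretically, using the effective Nullstellensatz. Scheme-theoretic equations for pointed curves are known inside the infinite Grassmannian \cite{MP}, where the whole KP hierarchy is imposed.

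Our results have three limitations. They concern indecomposable $B$ only. At hyperelliptic points we obtain $\mathcal I(\mathcal J_g)$ as an annihilator, and we do not claim that minors generate it there. The size of $M(B)$ is exponential in $g$.

In Section \ref{sec2} we define $\Phi$ and collect the known results that we use. In Section \ref{sec3} we attach a formal arc to a KP solution over an Artinian ring. In Section \ref{sec4} we show that this arc lies on a flat family of curves, and we deduce Theorem \ref{thm:main}. Theorem \ref{thm:matrix} is proved in Section \ref{sec5}. Section \ref{sec6} gives an application to numerical Schottky tests.

\section{The Universal Parametrization}\label{sec2}

A {\em marked curve} is a smooth curve $C$ of genus $g$ with a symplectic basis $a_j,b_j$ of $H_1(C,\ZZ)$. Its vector $\omega=(\omega_1,\dots,\omega_g)^T$ of normalized differentials has periods $2\pi i\,e_j$ along $a_j$ and $Be_j$ along $b_j$. We write $\kappa:C\to\PP^{g-1}$ for the canonical map. Marked curves have a fine moduli space $\mathcal T_g$, the Torelli space, which is smooth of dimension $3g-3$. It carries the universal curve $\mathcal C_g\to\mathcal T_g$ and the period map $\per:\mathcal T_g\to\HH_g^\circ$. Changing the sign of all $a_j,b_j$ defines an involution $\sigma$ of $\mathcal T_g$ and of $\mathcal C_g$.

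A point $p\in C$ and a local coordinate $z$ at $p$ determine vectors $U,V,W$ by
\begin{equation}\label{eq:abel}
\int_p^z\omega\,=\,-Uz-\tfrac12Vz^2-\tfrac13Wz^3+\cdots.
\end{equation}
They depend only on the $3$-jet of $z$. Substituting $az+bz^2+b'z^3$ for $z$ has the effect
\begin{equation}\label{eq:action}
(U,V,W)\,\mapsto\,(aU,\ a^2V+2bU,\ a^3W+3abV+3b'U).
\end{equation}
Applying $\sigma$ and replacing $z$ by $-z$ gives $(U,-V,W)$.

We shall often write the Dubrovin quartics in the form
\begin{equation}\label{eq:linear}
F[\varepsilon]\,=\,\partial_U^4\hat\theta[\varepsilon](0)+\sum_{i,j}S_{ij}\,\partial_i\partial_j\hat\theta[\varepsilon](0)+d\,\hat\theta[\varepsilon](0),
\end{equation}
where $S$ is the symmetric matrix
\begin{equation}\label{eq:S}
S\,=\,\tfrac34VV^T+\tfrac32c\,UU^T-\tfrac12(UW^T+WU^T).
\end{equation}
Set $N=\binom{g+1}{2}+1$. Let $\Sigma(B)$ be the $2^g\times N$ coefficient matrix of \eqref{eq:linear}, viewed as a linear system in $d$ and the $S_{ij}$ with $i\leq j$. We use the following known results.

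\begin{itemize}
\item {\em Sasaki} \cite{Sas}. The matrix $\Sigma(B)$ has rank $N$ for all $B\in\HH_g^\circ$. So, for a solution with values in any local ring, $S$ and $d$ are determined by $B$ and $U$.
\item {\em Krichever} \cite[Theorem 3.1.3]{Dub}. The vectors in \eqref{eq:abel} satisfy \eqref{eq:hirota} for suitable $c,d$.
\item {\em Shiota} \cite{Shi}. The image of $\mathcal D_g$ in $\HH_g^\circ$ is the set $\mathcal J_g=\per(\mathcal T_g)$.
\item {\em Torelli, Oort-Steenbrink} \cite{OS}. The fibers of $\per$ are the $\sigma$-orbits, and $\mathcal T_g/\sigma\to\HH_g^\circ$ is an immersion. The fixed points of $\sigma$ are the hyperelliptic curves. Near each of them, $\sigma$ acts by $({\bf s},{\bf t})\mapsto({\bf s},-{\bf t})$ in suitable coordinates $({\bf s},{\bf t})\in\CC^{2g-1}\times\CC^{g-2}$.
\item {\em Schreieder} \cite[Theorem 1]{Sch}. Suppose $\Theta$ is irreducible and $\Theta=\Gamma+Z$, for a curve $\Gamma$ and a subvariety $Z$ of codimension two in $A$. Then $\Gamma$ is smooth, $(A,\Theta)$ is its Jacobian, and $\Gamma,Z$ are translates of the Brill-Noether loci $W_1(\Gamma),W_{g-2}(\Gamma)$.
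\end{itemize}

By the first two results, $c$ and $d$ are holomorphic functions on $\mathcal P_g$. As $\mathcal P_g$ is reduced, we obtain a morphism $\Phi:\mathcal P_g\to\mathcal D_g$. Before starting on the proof of Theorem \ref{thm:main}, we note what it says about the big Dubrovin threefold of a single curve \cite[\S4]{ACS}.

\begin{corollary}
Fix the Riemann matrix $B$ of a curve $C$, and consider the scheme defined by the Dubrovin quartics in $\{U\neq0\}$. If $C$ is not hyperelliptic then it is smooth with two connected components. If $C$ is hyperelliptic then it is irreducible of multiplicity $g-1$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, this scheme is smooth over $\per^{-1}(B)$, with connected fibers. In the first case $\per^{-1}(B)$ consists of two reduced points. In the second case its coordinate ring is $\CC[t_1,\dots,t_{g-2}]/\langle t_it_j\rangle$, which has length $g-1$.
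\end{proof}

From now on $R$ is a local Artinian $\CC$-algebra with residue field $\CC$. An {\em $R$-solution} is an $R$-valued point of $\mathcal D_g$. We say that it {\em lifts} if it is the image of an $R$-valued point of $\mathcal P_g$.

\begin{lemma}\label{lem:match}
Let $(B,U,V,W,c,d)$ and $(B,U,V',W',c',d')$ be $R$-solutions with $V-V'\in RU$. If the second one lifts, then so does the first.
\end{lemma}

\begin{proof}
Using $b$ in \eqref{eq:action}, we arrange that $V'=V$. Sasaki's result gives $S=S'$ and $d=d'$. Hence $UX^T+XU^T=0$ for $X=W-W'-\frac32(c-c')U$. Some coordinate of $U$ is a unit, so $X=0$. Using $b'$ in \eqref{eq:action}, we can therefore arrange that $W'=W$. The same argument now gives $c'=c$.
\end{proof}

\begin{lemma}\label{lem:inj}
The map $\Phi$ is injective on points.
\end{lemma}

\begin{proof}
Take two points with the same image. By Torelli's theorem they have the same curve $C$, and their markings agree up to sign. Since $[U]=\kappa(p)$, we may assume that they have the same point $p$, after applying the hyperelliptic involution if necessary. Suppose the markings are opposite. Then \eqref{eq:action} gives $V\equiv-V$ modulo $U$, so $\kappa$ is ramified at $p$. Thus $p$ is a Weierstrass point of a hyperelliptic curve, and the involution makes the markings equal while fixing $p$. Finally, the action \eqref{eq:action} is free when $U\neq0$, so the two jets agree.
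\end{proof}

\section{Formal Arcs from Wave Functions}\label{sec3}

Fix an $R$-solution. Now $A$ is an abelian scheme over $R$, and $\theta$ is an $R$-valued holomorphic function. We write $A_0,\Theta_0,U_0$, and so on, for reductions modulo the maximal ideal of $R$. The derivative $\theta_x$ is a section of $\OO_\Theta(\Theta)$. Its reduction is nonzero, because an ample divisor is not invariant under a flow. Since $\Theta_0$ is reduced and irreducible, the scheme
$$Y\,=\,\{\theta=\theta_x=0\}\,\subset\,A$$
is locally a complete intersection, flat over $R$. The sheaf $\OO_Y$ is an iterated extension of copies of $\OO_{Y_0}$, which has no embedded points. So a section of a line bundle on $Y$ is zero once it vanishes near a general point of each component. We call a subvariety of $A_0$ {\em invariant} if it is stable under translation by $\CC U_0$.

\begin{lemma}\label{lem:pm}
The sections $s_\pm=\theta_{xx}\pm\theta_y$ of $\OO_Y(\Theta)$ satisfy $s_+s_-=0$. Neither of them restricts to the zero section on the scheme $Y_0$.
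\end{lemma}

\begin{proof}
Modulo $\langle\theta,\theta_x\rangle$, equation \eqref{eq:hirota} reads $3s_+s_-=0$. For the second claim let $R=\CC$. The map ${\bf z}\mapsto-{\bf z}$ interchanges $s_+$ and $s_-$. If one of them is zero then both are, so $\theta_{xx}\in\langle\theta,\theta_x\rangle$. Then $Y_0$ is invariant, and its class $[\Theta_0]^2$ is pulled back from a quotient of $A_0$ of smaller dimension. This is impossible, since the square of a K\"ahler form has nonzero contraction with every nonzero vector.
\end{proof}

Here is the main result of this section. The induction in its proof is that of Arbarello and De Concini \cite{AD1,AD2}, and the residue computation follows Krichever \cite{Kri}. We arrange both so that they apply in the presence of nilpotents.

\begin{proposition}\label{prop:arc}
Suppose that no component of $Y_0$ is invariant, or else that $R=\CC$ and $Y_0$ is reduced. Then there is a series $\zeta=-U\epsilon-\frac12V\epsilon^2+\cdots$ in $R[[\epsilon]]^g$ such that
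\begin{equation}\label{eq:arc}
\theta({\bf z}+\zeta)\cdot s_+({\bf z})\,=\,0\qquad\text{on }Y.
\end{equation}
\end{proposition}

We prepare the proof with a local lemma. Choose $R$-linear coordinates $(x,{\bf z}')$ in which $\partial_U=\partial/\partial x$. Near a point of $\Theta_0\setminus Y_0$, the function $\theta$ is a unit times $\xi=x-x_0({\bf z}')$. A function with poles along $\Theta$ then has a Laurent expansion in $\xi$, whose coefficients are $R$-valued functions of ${\bf z}'$. Its {\em residue} is the coefficient of $\xi^{-1}$.

\begin{lemma}\label{lem:residue}
Suppose that $\theta^2h$ is holomorphic and that $h$ has residue zero along $\Theta_0\setminus Y_0$. Then $\theta^2h\in\langle\theta,\theta_x\rangle$ near every point ${\bf z}$ such that ${\bf z}+\CC U_0\not\subset\Theta_0$.
\end{lemma}

\begin{proof}
By Weierstrass preparation, $\theta$ is a unit times a monic polynomial $P$ in $x$. By Weierstrass division, $h$ is a holomorphic function plus $Q/P^2$, where $Q$ is a polynomial in $x$ of degree less than $2\deg P$. Expand $Q/P^2=\sum_{j\geq1}h_j({\bf z}')x^{-j}$ at $x=\infty$. All $h_j$ are holomorphic.

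Since $\Theta_0$ is reduced, the reduction of $P$ has distinct roots for ${\bf z}'$ in a dense open set. There $P$ splits locally as $\prod_i(x-x_i)$, and the hypothesis gives $Q/P^2=\sum_i\lambda_i(x-x_i)^{-2}$. So $h_1=0$, and the series $L=\sum_{j\geq2}h_jx^{1-j}/(1-j)$ equals $-\sum_i\lambda_i(x-x_i)^{-1}$ on that set. Hence $PL$ contains no negative powers of $x$ on that set, and by continuity the same holds everywhere. Thus $K=PL$ is a polynomial with holomorphic coefficients, and $Q=K_xP-KP_x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:arc}]
Set $f=\log\theta$ and $q=2f_{xx}$. For $\zeta\in\epsilon R[[\epsilon]]^g$ and $e\in R[[\epsilon]]$, we define
$$
\varphi\,=\,\frac{\theta({\bf z}+\zeta)}{\theta({\bf z})}\qquad\text{and}\qquad
E\,=\,2\varphi_x+\epsilon\bigl(\varphi_{xx}-\varphi_y+(q+e)\varphi\bigr).
$$
Writing $\psi=\theta({\bf z}+\zeta)$, we have
$$
\theta^2E\,=\,2(\psi_x\theta-\psi\theta_x)+\epsilon\bigl(\psi_{xx}\theta-2\psi_x\theta_x+\psi\theta_{xx}-\psi_y\theta+\psi\theta_y+e\psi\theta\bigr).
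$$
So $\theta^2E$ has holomorphic coefficients, and
\begin{equation}\label{eq:modY}
\theta^2E\,\equiv\,\epsilon\,\psi\,s_+\quad\bmod\langle\theta,\theta_x\rangle.
\end{equation}
It therefore suffices to choose $\zeta$ and $e$ so that $E=0$.

For $\zeta=-U\epsilon-\frac12V\epsilon^2$ and $e=0$ we have $\varphi=1-f_x\epsilon+\frac12(f_{xx}+f_x^2-f_y)\epsilon^2+\cdots$. This gives $E\equiv0$ modulo $\epsilon^3$. Suppose now that $E=h\epsilon^n+\cdots$ for some $n\geq3$. Translation by a period multiplies $\varphi$, and hence $E$, by a constant in $1+\epsilon R[[\epsilon]]$. So $h$ is periodic, and $\theta^2h$ is a section of $\OO_A(2\Theta)$. Adding $\zeta_n\epsilon^n$ to $\zeta$ and $e_{n-1}\epsilon^{n-1}$ to $e$ leaves the lower coefficients of $E$ unchanged, and it adds $2\partial_U\partial_{\zeta_n}f+e_{n-1}$ to $h$. Thus we must prove that
\begin{equation}\label{eq:goal}
h\ \text{ is an $R$-linear combination of }\ 1,\ \partial_U\partial_1f,\ \dots,\ \partial_U\partial_gf.
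\end{equation}

We first show that $h$ has residue zero. Near a point of $\Theta_0\setminus Y_0$, set $\nu=-\xi_y$. This is a function of ${\bf z}'$ alone. We expand
$$
q=-2\xi^{-2}+q_0+q_1\xi+\cdots\qquad\text{and}\qquad\varphi=\alpha\xi^{-1}+\beta+\gamma\xi+\cdots.
$$
After division by $\theta^2$, equation \eqref{eq:hirota} becomes
$$f_{xxxx}+\tfrac32q^2-4f_{xt}+6cf_{xx}+3f_{yy}+8d\,=\,0.$$
The $x$-derivatives of meromorphic functions have no residue. The residues of $q^2$ and $f_{yy}$ are $-4q_1$ and $-\nu_y$. Therefore $\nu_y+2q_1=0$. Next, put $\mu=2+\epsilon\nu$ and $\tilde q=q_0+e$. The coefficients of $\xi^{-2},\xi^{-1},\xi^0$ in $E$ are
$$
E_{-2}=-\mu\alpha-2\epsilon\beta,\qquad
E_{-1}=\epsilon(\tilde q\alpha-\alpha_y-2\gamma),\qquad
E_0=\mu\gamma+\epsilon(\tilde q\beta-\beta_y+q_1\alpha).
$$
These satisfy the identity
$$
\mu E_{-1}\,=\,\epsilon\bigl((E_{-2})_y-\tilde qE_{-2}-2E_0\bigr)+\epsilon^2(\nu_y+2q_1)\alpha.
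$$
The last term is zero, $\mu$ is a unit, and $E_{-2},E_0$ are divisible by $\epsilon^n$. Hence $E_{-1}$ is divisible by $\epsilon^{n+1}$, so the residue of $h$ vanishes.

We next show that $\theta^2h$ vanishes on $Y$. Let $Z$ be a component of $Y_0$. If $Z+\CC U_0\subset\Theta_0$, then the Zariski closure of $Z+\CC U_0$ is irreducible and invariant. It cannot be $\Theta_0$, so it is $Z$. Hence, if $Z$ is not invariant, Lemma \ref{lem:residue} applies at its general point. If $Z$ is invariant, then by hypothesis $R=\CC$ and $Y$ is reduced. Here $\theta_{xx}$ vanishes on $Z$, and so does $\theta_y$ by Lemma \ref{lem:pm}. By \eqref{eq:modY}, $\theta^2h$ vanishes on $Z$. This proves the claim.

Consequently, the restriction of $\theta^2h$ to $\Theta$ is $\theta_x$ times a section of $\OO_\Theta(\Theta)$. The $R$-module of these sections has the basis $\partial_1\theta,\dots,\partial_g\theta$, and $H^0(\OO_A(\Theta))=R\theta$. Both facts are standard for $R=\CC$, and they follow for general $R$ from flatness by counting lengths. So there is $X\in R^g$ with $\theta^2h=-\theta_x\,\partial_X\theta$ on $\Theta$. The section $\theta^2(h-\partial_U\partial_Xf)$ of $\OO_A(2\Theta)$ then vanishes on $\Theta$, so it lies in $R\theta^2$. This is \eqref{eq:goal}.
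\end{proof}

\section{From Arcs to Curves}\label{sec4}

We keep the $R$-solution of Section \ref{sec3}. By Shiota's theorem, $A_0$ is the Jacobian of a curve $C$. We identify $\Theta_0$ with $W_{g-1}(C)$ by a translation, and we recall some classical facts \cite{ACGH}. The singular locus of $\Theta_0$ has dimension at most $g-3$. The smooth points are the effective divisors $D$ of degree $g-1$ with $h^0(D)=1$. The Gauss map sends $D$ to the unique canonical divisor containing it, so its fibers are finite. It is a local isomorphism at $D$ if that canonical divisor is reduced, since following simple zeros gives a local inverse.

For a subvariety $Z\subset A_0$, let $Z^\vee$ be the scheme of all ${\bf a}\in A_0$ such that $\theta({\bf z}+{\bf a})$ vanishes on $Z$. Up to sign, this is the theta-dual of \cite{PP}. The following lemma is well known.

\begin{lemma}\label{lem:jac}
\begin{enumerate}
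\item If $Z$ is a translate of $\pm W_{g-2}(C)$, then the scheme $Z^\vee$ is a translate of the smooth curve $\pm W_1(C)$. In particular, $Z$ is not invariant.
\item If $[U_0]\notin\kappa(C)$, then $Y_0$ is reduced.
\item If $[U_0]\in\kappa(C)$, then the cycle of $Y_0$ is $Z_1+Z_2$, where $Z_1$ and $Z_2$ are as in part 1 and are not necessarily distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be a line bundle of degree one such that $L(D)$ is effective for all effective $D$ of degree $g-2$. By Riemann-Roch, $h^0(K_C-L)\geq g-1$, so $L$ is effective. This determines $Z^\vee$ as a set. The Gauss image of $p+W_{g-2}$ is dense in the hyperplane $\kappa(p)^\perp\subset|K_C|$, because the fibers are finite. Hence the tangent space of $Z^\vee$ at $p$ is the line $\kappa(p)$, and $Z^\vee$ is smooth. If $Z$ were invariant, then so would be this curve of genus $g$, which is absurd.

On the smooth locus of $\Theta_0$, the scheme $Y_0$ is the preimage of the hyperplane $U_0^\perp\subset|K_C|$ under the Gauss map. Each component of $Y_0$ meets the smooth locus and dominates $U_0^\perp$. If $[U_0]\notin\kappa(C)$, then $U_0^\perp$ has no base points, so its general member is reduced. Thus $Y_0$ is generically reduced, and hence reduced. If $[U_0]=\kappa(p)$, then $Y_0$ is supported on the union of $p+W_{g-2}$ and $K_C-p-W_{g-2}$. Both have class $[\Theta_0]^2/2$ by Poincar\'e's formula. This gives part 3.
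\end{proof}

The next statement is essentially contained in \cite{AD2,Shi}. We derive it from the results quoted in Section \ref{sec2}.

\begin{proposition}\label{prop:points}
Every $\CC$-solution lifts. In particular, it satisfies $[U]\in\kappa(C)$.
\end{proposition}

\begin{proof}
Suppose that $[U]\notin\kappa(C)$. Then $Y$ is reduced, and Proposition \ref{prop:arc} provides an arc $\zeta$. By Lemma \ref{lem:pm} there is a component $Z$ of $Y$ on which $s_+\neq0$ and $s_-=0$. So $\theta_{xx}\neq0$ on $Z$, and $Z$ is not invariant. By \eqref{eq:arc}, the arc lies in an irreducible component of $Z^\vee$. That component is not contained in the stabilizer of $Z$, since the arc has tangent vector $-U$. Choose in it an irreducible curve $\Gamma$ through $0$ that does not lie in the stabilizer. Then $Z\subsetneq\Gamma+Z\subseteq\Theta$, so $\Theta=\Gamma+Z$. By the theorems of Schreieder and Torelli, $Z$ is a translate of $\pm W_{g-2}(C)$. Lemma \ref{lem:jac} now shows that $U$ is tangent to a translate of $\pm W_1(C)$, a contradiction.

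So $[U]=\kappa(p)$ for some $p$, and the image of $\Phi$ contains a point $(B,U,V',W',c',d')$. We have $S=S'$. Evaluating on covectors that annihilate $U$ gives $V\equiv\pm V'$ modulo $U$. We can change the sign of $V'$ by means of $\sigma$, so Lemma \ref{lem:match} applies.
\end{proof}

The key step is to pass from $\CC$ to $R$. We construct the curve as a subscheme of $A$, in the spirit of Welters \cite{Wel}. The arc makes this subscheme flat at one point, and that forces flatness everywhere.

\begin{proposition}\label{prop:lift}
Every $R$-solution lifts.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:points} and Lemma \ref{lem:jac}, the cycle of $Y_0$ is $Z_1+Z_2$, and no component is invariant. So Proposition \ref{prop:arc} provides an arc $\zeta$ over $R$.

Let $\Gamma\subset A$ be the largest closed subscheme such that the section $\theta({\bf z}+{\bf a})\,s_+({\bf z})$ vanishes on $Y\times_R\Gamma$. It exists and commutes with base change, because $Y$ is flat and projective over $R$. Indeed, after twisting by a sufficiently ample bundle on $Y$ and pushing forward to $A$, multiplication by this section becomes a map of vector bundles, and $\Gamma$ is its zero scheme.

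We identify the closed fiber $\Gamma_0$. Let $Z\subset Y_0$ be defined by the annihilator of $s_+$. Multiplication by $s_+$ embeds $\OO_Z$ into $\OO_{Y_0}(\Theta_0)$. Hence $\Gamma_0=Z^\vee$, and $Z$ has pure dimension $g-2$ and no embedded points. By Lemma \ref{lem:pm}, $Z$ is not empty, and its ideal contains the nonzero section $s_-$. So the cycle of $Z$ is nonzero and strictly smaller than $Z_1+Z_2$. Therefore $Z$ equals $Z_1$ or $Z_2$, with its reduced structure. By Lemma \ref{lem:jac}, the scheme $\Gamma_0$ is a translate of the smooth curve $\pm W_1(C)$.

We next prove that $\Gamma$ is flat over $R$. By \eqref{eq:arc}, the arc $\zeta$ lies in $\Gamma$. Choose a coordinate $z_i$ on $\CC^g$ such that the $i$-th entry of $U$ is a unit, and consider
$$R[[z_i]]\,\longrightarrow\,\widehat\OO_{\Gamma,0}\,\overset{\zeta}{\longrightarrow}\,R[[\epsilon]].$$
The composition is an isomorphism. So $z_i$ is a local parameter on the smooth curve $\Gamma_0$, and the first map is surjective by Nakayama's lemma. Hence both maps are isomorphisms, and $\Gamma$ is flat at the origin. Now filter by the powers of the maximal ideal of $R$. The kernel of the surjection
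$$\operatorname{gr}(R)\otimes_\CC\OO_{\Gamma_0}\,\longrightarrow\,\operatorname{gr}(\OO_\Gamma)$$
is a subsheaf of a free sheaf on an integral curve, and its stalk at the origin is zero. So the kernel is zero, which is the local criterion for flatness.

Thus $\Gamma$ is a smooth projective curve over $R$, with the section $0$ and the formal coordinate $\epsilon$. The inclusion identifies $H_1(\Gamma_0,\ZZ)$ with the period lattice, and the generators $2\pi i\,e_j,\,Be_j$ form a symplectic basis. The periods of $dz_1,\dots,dz_g$ on $\Gamma$ are these same generators. So the $dz_j$ are the normalized differentials, the Riemann matrix of $\Gamma$ is $B$, and the Abel map \eqref{eq:abel} is $\zeta$. We have found an $R$-valued point of $\mathcal P_g$ whose image has the given $B,U,V$. Lemma \ref{lem:match} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The map $\Phi$ is bijective, by Lemma \ref{lem:inj} and Proposition \ref{prop:points}. Hence $\mathcal D_g$ has dimension at least $3g+1$ at every point. Proposition \ref{prop:lift} for the dual numbers shows that $\Phi$ is surjective on Zariski tangent spaces. So those of $\mathcal D_g$ have dimension at most $3g+1$. It follows that $\mathcal D_g$ is smooth and that $\Phi$ is a bijective local isomorphism.
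\end{proof}

\section{Elimination by Linear Algebra}\label{sec5}

We now remove the parameters from \eqref{eq:linear}. Write $U=(u_1,\dots,u_g)^T$, and similarly for $V$ and $W$. First append the column $\bigl(\partial_U^4\hat\theta[\varepsilon](0)\bigr)_\varepsilon$ to $\Sigma(B)$. The minors of size $N+1$ of the resulting matrix are quartics in $U$. They span the space in \cite[Lemma 4.6]{ACS}, and we denote their set by $\mathcal G$.

Next, let $I$ be a set of $N$ rows of $\Sigma(B)$, with determinant $\Delta_I$. Applied to the corresponding equations \eqref{eq:linear}, Cramer's rule gives $\Delta_I\cdot S=S_I(U)$. Here $S_I(U)$ is a symmetric matrix of quartics in $U$, whose coefficients are polynomials in theta constants. Consider the bordered matrix
\begin{equation}\label{eq:border}
\begin{pmatrix}S_I(U)&U\\U^T&0\end{pmatrix}.
\end{equation}
Its $4\times4$ minors that use the last row and the last column have degree ten in $U$. Let $\mathcal H$ be the set of these minors, for all $I$.

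\begin{definition}\label{def:matrix}
Substitute $u_g=0$ in the forms in $\mathcal G\cup\mathcal H$. The matrix $M(B)$ is the Macaulay matrix of the resulting forms in degree $9g-8$. Its rows are indexed by the $m=\binom{10g-10}{g-2}$ monomials of that degree in $u_1,\dots,u_{g-1}$. Its columns are the coefficient vectors of all monomial multiples of these forms that have degree $9g-8$.
\end{definition}

We prove Theorem \ref{thm:matrix} by way of two lemmas. Let $\mathcal X\subset\HH_g^\circ\times\PP^{g-1}$ be the complex space defined by $\mathcal G\cup\mathcal H$. Let $\rho:\mathcal C_g\to\HH_g^\circ\times\PP^{g-1}$ be the map $(C,p)\mapsto(B,\kappa(p))$.

\begin{lemma}\label{lem:quotient}
The map $\rho$ is finite, and $\OO_{\mathcal X}$ is the sheaf of $\sigma$-invariants in $\rho_*\OO_{\mathcal C_g}$.
\end{lemma}

\begin{proof}
We work where a fixed $\Delta_I$ is a unit, and we put $T=S_I/\Delta_I$. Modulo $\mathcal G$ we have $S_{I'}=\Delta_{I'}T$ for every $I'$, so only the minors for $I$ matter. The equations \eqref{eq:linear} generate the same ideal as $\mathcal G$, the entries of $S-T$, and one equation that solves for $d$.

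By symmetry it suffices to treat the chart $u_1=1$. Consider the slice of $\mathcal D_g$ given by $(u_1,v_1,w_1)=(1,0,0)$. By \eqref{eq:abel}, these conditions say that the local coordinate has the same $3$-jet as $-\int_p\omega_1$. So Theorem \ref{thm:main} identifies the slice, as a complex space, with the open subset $\{\omega_1(p)\neq0\}$ of $\mathcal C_g$. The involution $\sigma$ acts on it by $V\mapsto-V$.

On the slice, \eqref{eq:S} gives $S_{11}=\frac32c$ and $S_{1j}=\frac32cu_j-\frac12w_j$. So the first row of $S=T$ solves for $c$ and $W$. The remaining equations are
$$
\bar T_{ij}=\tfrac34v_iv_j\quad(2\leq i,j\leq g),\qquad\text{where}\quad
\bar T_{ij}=T_{ij}-u_iT_{1j}-u_jT_{1i}+u_iu_jT_{11}.
$$
Writing $\OO$ for the structure sheaf of the chart, we conclude that $\rho$ is finite and
$$\rho_*\OO_{\mathcal C_g}\,=\,\OO[v_2,\dots,v_g]\big/\bigl\langle\mathcal G,\ \bar T_{ij}-\tfrac34v_iv_j\bigr\rangle.$$
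The generators of this ideal are even in the $v_i$. The even part of $\OO[v_2,\dots,v_g]$ is generated by the $v_iv_j$, and the relations among these are generated by the $2\times2$ minors of a symmetric matrix. Hence the sheaf of invariants is the quotient of $\OO$ by $\mathcal G$ and the $2\times2$ minors of $\bar T$.

Finally, replace $S_I$ by $T$ in \eqref{eq:border}. Adding multiples of the first and last rows and columns to the others turns this matrix into the direct sum of $\bar T$ and a $2\times2$ block of determinant $-1$. So all its $4\times4$ minors lie in the ideal of $2\times2$ minors of $\bar T$. Those that use the first and last rows and columns are, up to sign, exactly these minors.
\end{proof}

Let $\mathcal X'\subset\HH_g^\circ\times\PP^{g-2}$ be the section of $\mathcal X$ by $u_g=0$, and let $\pi$ be the projection to $\HH_g^\circ$. No canonical curve lies in a hyperplane, so $\mathcal X'$ is finite over $\HH_g^\circ$. The next lemma is a relative form of the classical Macaulay bound.

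\begin{lemma}\label{lem:koszul}
The cokernel of $M$ is locally isomorphic to $\pi_*\OO_{\mathcal X'}$.
\end{lemma}

\begin{proof}
Set $n=g-1$ and $k=9n+1=9g-8$. We replace each quartic in $\mathcal G$ by its multiples of degree ten. This changes neither $\mathcal X'$ nor the image of $M$. Let $K_\bullet$ be the Koszul complex of all these forms of degree ten on $\HH_g^\circ\times\PP^{n-1}$, twisted so that $K_j$ is a sum of copies of $\OO(k-10j)$. Its homology sheaves are supported on $\mathcal X'$, so they have no higher direct images. Hence the hyperdirect image of $K_\bullet$ in degree zero is $\pi_*\OO_{\mathcal X'}(k)$.

On the other hand, $R^i\pi_*K_j$ vanishes for $i>0$, unless $i=n-1$ and $k-10j\leq-n$. The last inequality forces $j\geq n+1$, so these terms have total degree $i-j\leq-2$. Therefore the same hyperdirect image is the cokernel of $\pi_*K_1\to\pi_*K_0$, which is the cokernel of $M$. Locally on $\HH_g^\circ$, some linear form has no zeros on $\mathcal X'$, and it trivializes $\OO_{\mathcal X'}(k)$.
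\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matrix}]
The divisor of $\omega_g$ on $\mathcal C_g$ is finite and flat of degree $2g-2$ over $\mathcal T_g$. Its structure sheaf pushes forward to a locally free $\OO_{\mathcal T_g}$-algebra $\mathcal N$ of that rank. Taking $\sigma$-invariants is exact. So Lemmas \ref{lem:quotient} and \ref{lem:koszul} show that the cokernel of $M$ is locally isomorphic to the algebra
$$\mathcal A\,=\,(\per_*\mathcal N)^\sigma.$$
A function annihilates $\mathcal A$ if and only if it annihilates $1\in\mathcal A$. This means that its pullback to the manifold $\mathcal T_g$ is zero, which proves part 2. It also shows that $\mathcal A=0$ outside $\mathcal J_g$.

Let $B$ belong to a non-hyperelliptic curve. Its two preimages in $\mathcal T_g$ are interchanged by $\sigma$, and $\per$ is an immersion at both. So $\mathcal A\simeq\OO_{\mathcal J_g}^{\,2g-2}$ near $B$. The corank is $2g-2$, and the Fitting ideal of index $2g-3$ is $\mathcal I(\mathcal J_g)$. That Fitting ideal is generated by the minors of $M$ of size $m-2g+3$. This proves part 3.

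Let $B$ belong to a hyperelliptic curve. Write $\CC\{{\bf s},{\bf t}\}=\OO^+\oplus\OO^-$ for the decomposition of the local ring of $\mathcal T_g$ under $\sigma$. By Oort-Steenbrink, $\OO^+$ is the local ring of $\mathcal J_g$ at $B$. The module $\OO^-$ is minimally generated by $t_1,\dots,t_{g-2}$. On the fiber of $\mathcal N$, the map $\sigma$ acts as the hyperelliptic involution. The divisor of $\omega_g$ is the pullback of a divisor of degree $g-1$ on $\PP^1$, so both eigenspaces have dimension $g-1$. Lifting a basis of eigenvectors gives
$$\mathcal A_B\,\simeq\,(\OO^+)^{g-1}\oplus(\OO^-)^{g-1}.$$
This module has $(g-1)^2$ minimal generators, which completes part 1.

The minors in part 4 generate the smallest ideal $\mathfrak a$ modulo which $\mathcal A_B$ is free of rank $(g-1)^2$. The hyperelliptic locus is defined in $\mathcal J_g$ by the products $t_it_j$, and $\mathcal A_B$ is free of that rank modulo these. Conversely, $\mathfrak a$ contains the annihilator $\mathcal I(\mathcal J_g)$. For $g\geq4$, the relations $(t_it_j)t_l=(t_it_l)t_j$ with $l\neq j$ show that its image in $\OO^+$ contains every $t_it_j$. At all other points the corank is at most $2g-2<(g-1)^2$, so these minors generate the unit ideal.
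\end{proof}

\section{Numerical Stability}\label{sec6}

In computations such as those in \cite{ACE}, the Dubrovin quartics are only known approximately. One then needs to know what a small residual says about $B$. We define
$$
r(B)\,=\,\inf\Bigl\{\,\max_\varepsilon\bigl|F[\varepsilon](U,V,W,c,d)\bigr|\;:\;(U,V,W,c,d)\in\CC^{3g+2},\ \|U\|=1\Bigr\}.
$$
Shiota's theorem and the \L ojasiewicz inequality bound the Euclidean distance from $B$ to $\mathcal J_g$ by an unspecified positive power of $r(B)$. Theorem \ref{thm:main} gives the optimal exponent.

\begin{theorem}\label{thm:stable}
For each compact set $\mathcal K\subset\HH_g^\circ$ there is a constant $\lambda>0$ such that
$$
\lambda^{-1}\,r(B)\,\leq\,\operatorname{dist}(B,\mathcal J_g)\,\leq\,\lambda\,r(B)\qquad\text{for all }B\in\mathcal K.
$$
\end{theorem}

\begin{proof}
The matrix $S$ in \eqref{eq:S} is unchanged when $(V,W)$ is replaced by $(V+2bU,\,W+3bV+3b^2U)$. It is also unchanged when $(W,c)$ is replaced by $(W-\frac32cU,\,0)$. So we may restrict to {\em normalized} parameters, for which $\|U\|=1$, $c=0$, and $V$ is Hermitian orthogonal to $U$.

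Suppose that $B\in\mathcal K$ and that all $|F[\varepsilon]|\leq1$. By Sasaki's result, $S$ and $d$ are bounded. Evaluating $S$ on covectors that annihilate $U$ bounds $V$, and then \eqref{eq:S} bounds $W$. Thus the normalized points with residual at most one lie in a compact subset of $\HH_g^\circ\times\{U\neq0\}$. By Theorem \ref{thm:main}, the $F[\varepsilon]$ generate the ideal of the manifold $\mathcal D_g$. On that compact set, the distance to $\mathcal D_g$ is therefore at most a constant times $\max_\varepsilon|F[\varepsilon]|$. Projecting to $\HH_g^\circ$ gives the second inequality when $r(B)<1$. For $r(B)\geq1$ it holds because the distance is bounded on $\mathcal K$.

For the first inequality we may assume that $B$ is close to $\mathcal J_g$, since $r$ is bounded on $\mathcal K$. A nearest point $B'\in\mathcal J_g$ then exists and lies in a fixed compact neighborhood of $\mathcal K$ in $\HH_g^\circ$. The normalized solutions for such $B'$ are uniformly bounded, by the argument above. The $F[\varepsilon]$ are locally Lipschitz in $B$, so these parameters have residual $O(\|B-B'\|)$ at $B$.
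\end{proof}

\end{document}
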